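\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rkintro}{Remark}
\newtheorem{expintro}{Example}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hor}{\mathrm h}
\newcommand{\ver}{\mathrm v}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Rad}{Rad}

\begin{document}

\title[Commensurated subgroups of non-archimedean lattices]{Completions and commensurated subgroups of lattices in non-archimedean products}
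\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The totally disconnected locally compact (tdlc) completions of a group are encoded by its commensurated subgroups. Margulis and Zimmer conjectured that in a higher rank $S$-arithmetic group every such subgroup is finite or $S'$-arithmetic for some $S'\subseteq S$.

We prove this conjecture for all irreducible cocompact lattices in products of two or more simple groups of higher rank over non-archimedean local fields, in any characteristic. As a consequence we determine all tdlc completions of these lattices. The main tool is a version of contraction groups and of Willis' scale for stationary sequences of compact open subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Many totally disconnected locally compact (tdlc) groups are obtained by completing a countable group. Simple algebraic groups over local fields arise in this way from $S$-arithmetic groups, and maximal Kac--Moody groups from minimal ones. Scale theory \cite{Wi94} gives means to analyse a completion. In particular, Baumgartner and Willis \cite{BW04} showed that the scale of an automorphism can be read off from the closure of a contraction group. Bischof and Marquis \cite{BM25} have computed these closures, and the nubs, in maximal Kac--Moody groups.

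Here we use contraction groups to find \emph{all} completions of a given group $\Gamma$. A subgroup $\Delta\le\Gamma$ is \emph{commensurated} if $\Delta\cap\gamma\Delta\gamma\inv$ has finite index in $\Delta$ for every $\gamma\in\Gamma$. These are exactly the preimages of compact open subgroups under homomorphisms from $\Gamma$ to tdlc groups \cite[\S3]{SW13}. In the late 1970s, Margulis and Zimmer conjectured that every commensurated subgroup of a higher rank $S$-arithmetic group is finite or $S'$-arithmetic for some $S'\subseteq S$. See \cite[\S1]{SW13}, where the problem is posed over all global fields. The conjecture strengthens Margulis' normal subgroup theorem.

Venkataramana \cite{Ve87} proved it for $\mathbf G(\ZZ)$ when $\mathbf G$ has $\mathbb Q$-rank at least two. Shalom and Willis \cite{SW13} used scale theory to treat Chevalley groups over number fields, and Shalom, Venkataramana and Willis \cite{SVW26} recently treated all non-uniform irreducible lattices in real Lie groups of higher rank. All these groups contain unipotent elements. Fisher, Mj and van Limbeek \cite{FMvL} obtained results which also apply to cocompact lattices, for subgroups assumed to be normal in a lattice. To our knowledge, the conjecture was not known for any cocompact lattice in a non-archimedean group.

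Such lattices present a specific difficulty. The approach of \cite{SW13} is to show that, in every action of $\Gamma$ on a tdlc group, the group of integral points normalizes a compact open subgroup. For a non-archimedean lattice that group is finite. Moreover, $\Gamma$ does have actions in which every element of infinite order has non-trivial scale, for instance on its ambient group.

Throughout, $r\ge2$ and $G=G_1\times\dots\times G_r$ with $G_i=\mathbf G_i(k_i)$. Here $k_i$ is a non-archimedean local field of any characteristic, and $\mathbf G_i$ is a simply connected, absolutely almost simple $k_i$-group of $k_i$-rank at least two. For $J\subseteq\{1,\dots,r\}$ set $G_J=\prod_{i\in J}G_i$. We let $\Gamma\le G$ be a cocompact lattice which is \emph{irreducible}, that is, which projects densely to $G_J$ for every proper subset $J$. Given compact open subgroups $I_i\le G_i$, the subgroups
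\[ \Gamma_J:=\Gamma\cap\Big(G_J\times\prod_{i\notin J}I_i\Big) \]
are commensurated. Our main result says that there are no others.

\begin{thmintro}\label{thm:A}
Every commensurated subgroup of $\Gamma$ is commensurable with $\Gamma_J$ for exactly one subset $J\subseteq\{1,\dots,r\}$.
\end{thmintro}

The proof is completed in \S\ref{ss:proofA}. In arithmetic terms the theorem reads as follows.

\begin{corintro}\label{cor:B}
Let $\mathbf G$ be a simply connected, absolutely almost simple, anisotropic group over a global field $K$, which is compact at all archimedean places. Let $S$ be a finite set of places containing the archimedean ones. Suppose that $\mathbf G$ is isotropic at two or more places of $S$, and has rank one at none of them. Then every commensurated subgroup of an $S$-arithmetic subgroup of $\mathbf G(K)$ is finite or $S'$-arithmetic for some $S'\subseteq S$.
\end{corintro}

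\begin{expintro}
The corollary applies to $\mathrm{Spin}_n(\ZZ[1/m])$, for the sum of $n\ge7$ squares, if $m$ has at least two prime divisors. It also applies to $\mathrm{SL}_1(D)$, for a central division algebra $D$ of odd prime degree over $\mathbb F_q(t)$, if $D$ splits at two places of $S$.
\end{expintro}

Theorem~\ref{thm:A} also yields a superrigidity statement in which the target is an arbitrary tdlc group.

\begin{corintro}\label{cor:C}
Let $\rho\colon\Gamma\to H$ be a homomorphism with dense image in a non-discrete tdlc group. Then there are a compact normal subgroup $C\le H$, a proper subset $J\subset\{1,\dots,r\}$ and an isomorphism $H/C\cong G_J/Z(G_J)$ under which $\rho$ becomes the projection.
\end{corintro}

In particular all nubs of $H$ lie in $C$, since linear groups over local fields have trivial nubs. By \cite{BRR08} (see also \cite{BM25}), $H$ is therefore never a maximal Kac--Moody group whose Weyl group is irreducible, infinite and non-affine.

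\begin{rkintro}
We do not settle the conjecture in full. Our proof needs two factors, property (T) and cocompactness. Thus it does not cover lattices in a single factor, factors of rank one, or non-uniform lattices such as minimal Kac--Moody groups.
\end{rkintro}

\subsection*{Overview}
Section~\ref{s:prelim} attaches to a homomorphism $\Gamma\to H$ an averaged logarithmic scale on $G$, which we call the drift. In Section~\ref{s:contraction} we show that the drift of an element $a\in G$ is carried by a locally elliptic subgroup $N_a\le H$, depending on a point of $G$.

We then split $G$ into a horizontal and a vertical factor. The drift only describes typical directions in $G$, while a commensurated subgroup $\Delta$ may consist of atypical elements. Sections~\ref{s:extremal} and \ref{s:uniform} bridge this gap by proving estimates which hold along \emph{every} horizontal segment.

In Section~\ref{s:comm} we apply these estimates to elements of $\Delta$, and find a vertical element $b$ such that $N_b$ has small horizontal drift. Property (T) then produces two commuting normal subgroups, which separate the two directions, and this forces the horizontal drift to vanish. The general plan of combining vanishing exponents with property (T) is familiar from \cite{BFH22}.

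\section{Preliminaries}\label{s:prelim}

\subsection{Totally disconnected locally compact groups}\label{ss:tdlc}

Let $H$ be a second countable tdlc group, and let $\Sub(H)$ be the compact metrizable space of its closed subgroups, with the Chabauty topology. For $E\in\Sub(H)$ and compact open subgroups $V,W\le H$, set
\[ d_E(V,W):=\log[E\cap W:E\cap W\cap V],\qquad \beta_E(V,W):=d_E(V,W)-d_E(W,V). \]
The function $d_E$ is not symmetric, but it satisfies the triangle inequality and increases with $E$. We write $d:=d_H$. If $\mu$ is a Haar measure on $E$, then $\beta_E(V,W)=\log\mu(E\cap W)-\log\mu(E\cap V)$. Thus $\beta_E$ is additive along chains of subgroups, and $\beta_E\le d_E$.

The index defining $d_E(V,W)$ is the number of cosets of $V\cap W$ in $W$ which meet $E$. Hence $d_E(V,W)$ and $\beta_E(V,W)$ are continuous in $E$. Recall that in $\Sub(H)$ a decreasing sequence converges to its intersection, and an increasing sequence to the closure of its union.

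A locally compact group is \emph{locally elliptic} if each compact subset lies in a compact subgroup. By results of Platonov (see \cite[\S4.D]{CH16}), this property is stable under extensions, and $H$ has a largest closed normal locally elliptic subgroup $\Rad(H)$. Moreover $\Rad(H/\Rad(H))=\{1\}$. If $\Rad(H)=\{1\}$, then $\Rad(\Theta)=\{1\}$ for every closed normal subgroup $\Theta$ of $H$.

\begin{lemma}\label{lem:LE}
The closure $C$ of an increasing union $C_0$ of compact subgroups of $H$ is locally elliptic.
\end{lemma}
\begin{proof}
Let $W\le C$ be compact open. Each compact subset of $C$ lies in a symmetric compact set $\Omega$ with $\Omega=W\Omega W$. By density there is a finite symmetric set $F\subseteq C_0$ with $\Omega=FW=WF$. Then $\langle\Omega\rangle=\langle F\rangle W$ is relatively compact.
\end{proof}

We also use the following theorem of Schlichting and Bergman--Lenstra \cite{BL89}: if a group of automorphisms of $H$ moves a compact open subgroup by a bounded amount for $d$, then it stabilizes a compact open subgroup.

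\subsection{Simple groups over local fields}\label{ss:alg}

General references are \cite{Ma91} and \cite[\S2]{Be97}. The groups $G_i$ are perfect, and they and their lattices have property (T). Every proper open subgroup of $G_i$ is compact \cite{Pr82}. By the normal subgroup theorem, every infinite normal subgroup of $\Gamma$ has finite index. By irreducibility, each $G_i$ acts ergodically on $\Gamma\backslash G$.

Fix a maximal split torus of $\mathbf G_i$ and a minimal parabolic subgroup $P_i\le G_i$ containing it. Let $A_i$ be the group of values of the cocharacters of the torus at a uniformizer. It is a lattice in $\fa_i:=A_i\otimes\RR$, which carries a Euclidean norm $|\cdot|$ invariant under the Weyl group. We write $A_i$ multiplicatively in $G_i$ and additively in $\fa_i$. Let $A_i^+$ be the set of $y\in A_i$ such that $(y^{-n}py^n)_{n\ge0}$ is bounded for all $p\in P_i$. It spans a closed Weyl chamber $\fa_i^+$, and we call $y$ \emph{regular} if it lies in the interior of this chamber.

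The commensurability class of $\Gamma_J$ does not depend on the $I_i$. We choose $I_i$ with an Iwahori factorization:
\begin{equation}\label{eq:iwahori}
I_i=I_i^-I_i^+,\qquad yI_i^-y\inv\subseteq I_i^-,\qquad y\inv I_i^+y\subseteq I_i^+\qquad(y\in A_i^+).
\end{equation}
Here $I_i^+=I_i\cap P_i$, and $I_i^-$ is open in the unipotent radical of the opposite parabolic subgroup. The Haar measure of $I_i$ is the product of those of $I_i^-$ and $I_i^+$. Compact groups and $\Gamma\backslash G$ always carry their invariant probability measures. We write $P,A,\fa,I,\dots$ for the products over all $i$.

By the Cartan decomposition, there are a map $\kappa\colon G\to A^+$, defined factor by factor, and a compact set $\Omega\subseteq G$ with $g\in\Omega\kappa(g)\Omega$ for all $g$. Multiplying $g$ on either side by elements of a compact set changes $\kappa(g)$ by a bounded amount. For each simple restricted root $\alpha$ of $G_1$, there is an absolutely irreducible $k_1$-representation $\sigma_\alpha$ with
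\[ \log\|\sigma_\alpha(g)\|=\omega_\alpha(\kappa(g))+O(1)\qquad(g\in G_1), \]
where $\omega_\alpha$ is a positive multiple of the corresponding fundamental weight.

In a unitary representation, $e_L$ denotes the projection onto the vectors fixed by a compact subgroup $L$.

\begin{lemma}\label{lem:decay}
There are $C,c_0>0$ such that $\|e_{I_i}\pi(y)e_{I_i}\|\le Ce^{-c_0|y|}$ for all $i$, all $y\in A_i^+$ and all unitary representations $\pi$ of $G_i$ without non-zero invariant vectors.
\end{lemma}
\begin{proof}
By \eqref{eq:iwahori}, the map $y\mapsto e_{I_i}\pi(y)e_{I_i}$ is multiplicative on the finitely generated monoid $A_i^+$. Let $y\neq1$. For large $n$, the groups $I_i$ and $y^nI_iy^{-n}$ generate an open subgroup, which is non-compact because the compact subgroups of $G_i$ have bounded volume. So they generate $G_i$. By property (T), $\|e_{I_i}\pi(y^n)e_{I_i}\|$ is then bounded away from $1$, uniformly in $\pi$. Apply this to the generators of $A_i^+$.
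\end{proof}

\subsection{Random subgroups and their drift}\label{ss:drift}

From now on, $\rho\colon\Gamma\to H$ is a homomorphism with dense image in a second countable tdlc group, and $\Gamma$ acts on $H$ by conjugation. Since $\Gamma$ acts on $G/I$ with finite stabilizers, there is a $\Gamma$-equivariant, right $I$-invariant map $V$ from $G$ to the set of compact open subgroups of $H$. We abbreviate
\[ d_E(g,g'):=d_E(V(g),V(g')),\qquad \beta_E(g,g'):=\beta_E(V(g),V(g')). \]
As $\Gamma$ is cocompact, $d(g,gx)$ is bounded for $g\in G$ and $x$ in a compact set. In particular there is a constant $\Lambda$ with $d(g,gy)\le\Lambda|y|$ for all $g\in G$ and $y\in A$.

A \emph{random subgroup} is a Borel probability measure on $\Gamma\backslash(G\times\Sub(H))$ which projects to the invariant measure on $\Gamma\backslash G$. We denote a sample by $(g,E)$, and the random subgroup itself by $E$. The group $G$ acts on random subgroups by right translation of $g$. A \emph{field} is a $\Gamma$-equivariant Borel map $E\colon G\to\Sub(H)$. Fields define random subgroups, and closed normal subgroups of $H$ are constant fields.

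Suppose that the random subgroup $E$ is invariant under a subgroup $Q\le G$. For $x\in Q$ we define the \emph{drift} and the \emph{flux} of $E$ by
\[ \lambda_E(x):=\lim_{n\to\infty}\tfrac1n\,\EE\, d_E(g,gx^n)=\inf_n\tfrac1n\,\EE\, d_E(g,gx^n),\qquad \chi_E(x):=\EE\,\beta_E(g,gx). \]
The drift is invariant under conjugation in $Q$ and increases with $E$. The flux is a homomorphism $Q\to\RR$, and
\begin{equation}\label{eq:flux}
\chi_E(x)=\lambda_E(x)-\lambda_E(x\inv).
\end{equation}
Suppose that $Q\supseteq A$. By subadditivity, $\lambda_E$ extends to a non-negative, sublinear, $\Lambda$-Lipschitz function on $\fa$, and $\EE\,d_E(g,gy)=\lambda_E(y)+o(|y|)$ for $y\in A$. Likewise $\chi_E$ extends to a linear form on $\fa$ with $\chi_E\le\lambda_E$.

\section{Contraction groups along stationary sequences}\label{s:contraction}

\subsection{A formula for the drift}

Let $T$ be an invertible measure preserving transformation of a probability space. Consider a closed subgroup $E\le H$ and sequences $(V_n)_{n\in\ZZ}$ and $(W_n^k)_{n\in\ZZ}$, $k\in\NN$, of compact open subgroups of $H$, all depending measurably on a point of this space. We call these data \emph{stationary} if composing with $T$ has the effect of shifting $n$ by one, up to a simultaneous conjugation.

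The next proposition extends the description of the scale in \cite{BW04}. Intersections of closures of this kind already appear in \cite{Wi04}. The proof adapts the classical fact that the mutual information of two adjacent blocks of a stationary process is sublinear.

\begin{proposition}\label{prop:BW}
For stationary data as above, assume that $V_n\ge W_n^k\ge W_n^{k+1}$, and that $d(V_0,V_1)$, $d(V_1,V_0)$ and each $\log[V_0:W_0^k]$ are integrable. Then
\[ N:=\bigcap_k\ \overline{\bigcup_m\Big(E\cap\bigcap_{n\ge m}W_n^k\Big)} \]
is locally elliptic, and $\EE\,\beta_N(V_0,V_1)=\lambda$, where $\lambda:=\lim_n\frac1n\EE\,d_E(V_0,V_n)$.
\end{proposition}
\begin{proof}
Fix $k$. For $X\subseteq\ZZ$ set $W_X:=E\cap\bigcap_{n\in X}W_n^k$, and let $C$ be the closure of $\bigcup_mW_{[m,\infty)}$. It is locally elliptic by Lemma~\ref{lem:LE}. By dominated convergence as $k\to\infty$, it suffices to show that $\EE\,\beta_C(V_0,V_1)=\lambda$. Replacing $V_n$ by $W_n^k$ changes the integrand by the coboundary of an integrable function, and does not change $\lambda$. So we may assume that $V_n=W_n^k$.

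For finite $X$ and non-empty $Y$, set $h(X|Y):=\EE\log[W_Y:W_{X\cup Y}]$. This quantity is shift invariant, decreases in $Y$, is continuous along increasing unions of sets $Y$, and satisfies
\[ h(X\cup X'|Y)=h(X|Y)+h(X'|X\cup Y). \]
Put $u_m:=h(0\,|\,[m,\infty))$. Then $\EE\,\beta_{W_{[m,\infty)}}(V_0,V_1)=u_m-u_{m-1}$. Hence $\EE\,\beta_C(V_0,V_1)=\lim u_m/m$, whereas $\lambda=\lim h(0|m)/m$. By the rules just listed,
\begin{align*}
0\le h(0|m)-u_m&\le h([0,m]\,|\,m)-h([0,m]\,|\,[m,\infty))\\
&=\sum_{j=1}^m\big(h(0\,|\,[1,j])-h(0\,|\,[1,\infty))\big)=o(m).\qedhere
\end{align*}
\end{proof}

Let $(\Omega_k)$ be an increasing sequence of compact open neighbourhoods of $1$ which exhausts $G$. For $a\in A$ we define a field by
\[ N_a(g):=\bigcap_k\ \overline{\bigcup_m\ \bigcap_{n\ge m}\ \bigcap_{x\in\Omega_k}V(ga^nx)}. \]
Clearly $N_a(gp)=N_a(g)$ whenever $(a^{-n}pa^n)_{n\ge0}$ is bounded.

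\begin{corollary}\label{cor:Na}
We have $\lambda_{N_a}(a\inv)=0$. Moreover, $\chi_{E\cap N_a}(a)=\lambda_E(a)$ for every $a$-invariant random subgroup $E$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:BW} with $V_n=V(ga^n)$ and $W_n^k=\bigcap_{x\in\Omega_k}V(ga^nx)$. It gives an $a$-invariant random subgroup $N\le E\cap N_a$ with $\chi_N(a)=\lambda_E(a)$. For $E=H$ we have $N=N_a$, so $\chi_{N_a}(a)\ge\lambda_{N_a}(a)$, and the first claim follows from \eqref{eq:flux}. In general
\[ \lambda_E(a)=\chi_N(a)\le\lambda_{E\cap N_a}(a)\le\lambda_E(a), \]
and $\lambda_{E\cap N_a}(a)=\chi_{E\cap N_a}(a)$ by the first claim.
\end{proof}

\subsection{Fields of small drift}

We write $\Gamma_1:=\Gamma_{\{1\}}$. This group has property (T).

\begin{lemma}\label{lem:gap}
Let $E$ be a right $G_1$-invariant field with $\lambda_E(a)<c_0|a|$ for some $a\in A_1^+$. Then there is a $\Gamma_1$-invariant probability measure $\theta$ on $H$ with the following properties.
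\begin{enumerate}
\item If $\Theta$ is a closed normal subgroup of $H$ with $\theta(\Theta)=1$, then $\Theta\cap E(g)$ is open in $E(g)$ for almost every $g$.
\item If $E=H$, then $\theta$ is absolutely continuous.
\end{enumerate}
\end{lemma}
\begin{proof}
Give $E(g)$ the left Haar measure for which $E(g)\cap V(g)$ has mass one. This defines a measure on $\Gamma\backslash\{(g,v)\mid v\in E(g)\}$ which is quasi-invariant under $G_1$. Let $\pi$ be the associated unitary representation. The indicator function $\psi$ of $\{v\in V(g)\}$ is an $I_1$-fixed unit vector, and
\[ \langle\pi(a^n)\psi,\psi\rangle=\EE\exp\Big(-\tfrac12d_E(g,ga^n)-\tfrac12d_E(ga^n,g)\Big). \]
Since $G_1$ is perfect, \eqref{eq:flux} gives $\lambda_E(a\inv)=\lambda_E(a)$. By Jensen's inequality the coefficient is thus at least $e^{-n\lambda_E(a)-o(n)}$. By Lemma~\ref{lem:decay}, $\pi$ has an invariant unit vector.

Its squared modulus defines a $G_1$-invariant probability measure, which by ergodicity projects to the invariant measure on $\Gamma\backslash G$. The conditional measures $\theta_g$ are absolutely continuous on $E(g)$ and $\Gamma$-equivariant. Up to a null set, they depend only on the image of $g$ in $G/G_1$. Let $\theta$ be their average over $\prod_{i\ge2}I_i$. It is $\Gamma_1$-invariant, and (2) is clear. In (1), equivariance and irreducibility give $\theta_g(\Theta)=1$ for almost every $g$. So $\Theta\cap E(g)$ has positive measure in $E(g)$, and is open.
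\end{proof}

\section{An extremal random subgroup}\label{s:extremal}

In this section and the next, we fix a decomposition $G=G_\hor\times G_\ver$ into two non-trivial subproducts, and use the same subscripts for $P,A,\fa,I,\kappa$. All statements remain valid when $\hor$ and $\ver$ are interchanged. For $a\in A_\hor^+$ and $b\in A_\ver^+$, the field $N_a$ is right invariant under $P_\hor\times G_\ver$, and $N_b$ under $G_\hor\times P_\ver$.

The function $\lambda_{N_b}$ may have a corner at $a$. We need a subgroup whose flux is tangent to it on the side of $-b$. We construct one by averaging, as is done for horofunctions in \cite{KL06}.

\begin{proposition}\label{prop:extremal}
Let $a\in A_\hor^+$ and $b\in A_\ver^+$ be regular. There is a $P$-invariant random subgroup $M\le N_a\cap N_b$ such that
\[ \chi_M(a)=\lambda_{N_b}(a)\qquad\text{and}\qquad \lim_{s\to\infty}\big(\lambda_{N_b}(sa-b)-\chi_M(sa-b)\big)=0. \]
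\end{proposition}
\begin{proof}
Set $E:=N_b$. The function $s\mapsto\lambda_E(sa)-\lambda_E(sa-b)$ is bounded, and is non-decreasing for $s\ge0$ by sublinearity. Let $\ell$ be its limit.

Let $Q$ be a countable dense subgroup of the centralizer of $a$ in $P$. For finite $F\subseteq Q$ and $t,u\in\ZZ$, define the field
\[ D^F_{t,u}(g):=E(g)\cap\bigcap_{f\in F}V(gfa^tb^{-u}). \]
For positive integers $s,q$, let $\nu_{s,q}$ be the law of $(g,(D^F_{t,u}(g))_F)$, where $g\in\Gamma\backslash G$, $t\in\{1,\dots,sq\}$ and $u\in\{0,\dots,q-1\}$ are uniform and independent. It is a measure on the compact metrizable space $\Gamma\backslash(G\times\prod_F\Sub(H))$. Let $\nu_s$ be a limit point of $\nu_{s,q}$ as $q\to\infty$, and let $\nu$ be a limit point of $\nu_s$ as $s\to\infty$. For a sample $(g,(D^F)_F)$ of $\nu$, the groups $D^F$ decrease with $F$, and $D^\varnothing=E(g)$. Set
\[ D:=\bigcap_FD^F,\qquad M:=D\cap N_a(g). \]

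\emph{Invariance.} For $z\in Q$ we have $D^F_{t,u}(gz)=D^{zF}_{t,u}(g)$, so $D$ is $Q$-invariant. If $p$ lies in the unipotent radical of $P_\hor$, then $a^{-t}f\inv pfa^t\to1$ for all $f\in Q$. Hence $D^F_{t,u}(gp)=D^F_{t,u}(g)$ for all $g,u$ once $t$ is large, and $D$ is $p$-invariant. Thus $D$ is invariant under a dense subgroup of $P$, hence under $P$, and so is $M$. Finally $D^{\{1\}}$ is $b$-invariant, because $D^{\{1\}}_{t,u}(g)=D^{\{1\}}_{t,u+1}(gb)$.

\emph{Flux along $a$.} For compact open subgroups $V,V',W$ we have
\begin{equation}\label{eq:horo}
\beta_{E\cap W}(V,V')=d_E(V,W)-d_E(V',W).
\end{equation}
Let $F\neq\varnothing$. The group $W:=\bigcap_{f\in F}V(gfb^{-u})$ satisfies $d(V(g),W)+d(W,V(g))\le C_Fq$ for some constant $C_F$. As $D^F_{t,u}(g)=D^F_{0,u}(ga^t)$, a change of variables and \eqref{eq:horo} give
\[ \sum_{t=1}^{sq}\int\beta_{D^F_{t,u}(g)}(g,ga)\,dg=\int\beta_{D^F_{0,u}(g)}(ga^{-sq},g)\,dg\ge sq\,\lambda_E(a)-C_Fq. \]
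Hence $\EE\,\beta_{D^F}(g,ga)\ge\lambda_E(a)$ under $\nu$. Letting $F$ grow, we get $\chi_D(a)\ge\lambda_E(a)$, so that $\lambda_D(a)=\lambda_E(a)$. Corollary~\ref{cor:Na} now yields $\chi_M(a)=\lambda_E(a)$.

\emph{Flux along $b$.} Set $\Psi(t,u):=\EE\,d_E(g,ga^tb^{-u})$. By \eqref{eq:horo}, the mean of $\beta_{D^{\{1\}}}(g,gb)$ under $\nu_{s,q}$ is
\[ \frac1{sq^2}\sum_{t=1}^{sq}\big(\Psi(t,0)-\Psi(t,q)\big). \]
As $q\to\infty$, this tends to $\frac1s\int_0^s(\lambda_E(\tau a)-\lambda_E(\tau a-b))\,d\tau$. Thus $\chi_{D^{\{1\}}}(b)=\ell$. For subgroups of $N_b$, flux and drift along $b$ agree by Corollary~\ref{cor:Na}. As $M\le D^{\{1\}}$, it follows that $\chi_M(b)\le\ell$. Therefore
\[ 0\le\lambda_E(sa-b)-\chi_M(sa-b)\le\lambda_E(sa-b)-\lambda_E(sa)+\ell, \]
and the right-hand side tends to $0$.
\end{proof}

We denote by $\chi_{a,b}$ the restriction of $\chi_M$ to $\fa_\hor$. It is $\Lambda$-Lipschitz. Since $\lambda_{N_b}$ is invariant under conjugation in $G_\hor$, we have $\chi_{a,b}(wa)\le\lambda_{N_b}(wa)=\chi_{a,b}(a)$ for each simple reflection $w$. As $a$ is regular, $\chi_{a,b}$ is therefore \emph{dominant}: it is a non-negative combination of the fundamental weights.

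\section{Uniform estimates}\label{s:uniform}

In this section all error terms are uniform in the base point $x\in G$. For a vector $y$, the notation $o(|y|)$ allows a bounded additive error.

\subsection{Equidistribution}

\begin{lemma}\label{lem:mixing}
There are $C,c>0$ with the following property. Let $f$ be a bounded, right $I_\ver^+$-invariant Borel function on $\Gamma\backslash G$, and let $\Omega\subseteq I_\hor$ be compact open of measure $|\Omega|$. Then for all $x\in G$ and $z\in A_\ver^+$,
\[ \Big|\frac1{|\Omega|}\int_\Omega\int_{I_\ver^-}f(x\omega uz)\,du\,d\omega-\int_{\Gamma\backslash G}f\,\Big|\le C\,|\Omega|^{-1/2}e^{-c|z|}\|f\|_\infty. \]
\end{lemma}
\begin{proof}
Let $\pi$ be the representation of $G$ on $L^2(\Gamma\backslash G)$. Let $\psi$ be the density of the image in $\Gamma\backslash G$ of the uniform measure on $x\Omega I_\ver$. It is $I_\ver$-invariant, and $\|\psi\|_2\le C|\Omega|^{-1/2}$ by cocompactness. By \eqref{eq:iwahori}, the average in the statement equals $\langle\pi(z)f,\psi\rangle$. Since $zI_\ver^-z\inv\subseteq I_\ver$, we may replace $f$ here by $e_{I_\ver^-}f=e_{I_\ver}f$. Now apply Lemma~\ref{lem:decay} to the orthogonal complement of the constants, in a factor where $z$ has its largest component.
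\end{proof}

\subsection{Upper bound}

The following is analogous to the uniform upper bound for subadditive cocycles over uniquely ergodic systems \cite{Fu97}.

\begin{proposition}\label{prop:upper}
Let $E$ be a field which is right invariant under $G_\hor\times P_\ver$. Then for $w\in A_\hor A_\ver^+$,
\begin{align*}
\int_{I_\ver^-}d_{E(xu)}(xu,xuw)\,du&\le\lambda_E(w)+o(|w|),\\
\int_{I_\ver^-}d_{E(xu)}(xuw,xu)\,du&\le\lambda_E(w\inv)+o(|w|).
\end{align*}
\end{proposition}
\begin{proof}
We prove the first inequality; the proof of the second is the same. Let $\eps>0$. Both sides are Lipschitz in $w$. So it suffices to bound the integral by $\lambda_E(w)+2\eps|w|$ for all high powers $w$ of finitely many elements $w_0=yz$, with $y\in A_\hor$ and $1\ne z\in A_\ver^+$, whose directions are $\eps$-dense. Replacing $w_0$ by a power, we may assume that $f(g):=d_{E(g)}(g,gw_0)$ has mean at most $\lambda_E(w_0)+\eps|w_0|$. We have
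\[ d_{E(xu)}(xu,xuw_0^n)\le\sum_{j=0}^{n-1}f(xy^juz^j). \]
The function $f$ is right invariant under $I_\ver^+$ and under $\Omega:=I_\hor\cap yI_\hor y\inv$. By Lemma~\ref{lem:mixing}, the integral of the $j$th term tends to the mean of $f$ as $j\to\infty$, uniformly in $x$.
\end{proof}

\subsection{Lower bound}

\begin{proposition}\label{prop:lower}
The following estimates hold for $y\in A_\hor^+$.
\begin{enumerate}
\item If $a\in A_\hor^+$ and $b\in A_\ver^+$ are regular, then
\[ \int_{I_\hor^-}d_{N_a(xu)}(xy\inv,x)\,du\ge\chi_{a,b}(y)-o(|y|). \]
\item If $R$ is a closed normal subgroup of $H$ with $\lambda_R=0$ on $\fa_\ver$, then $d_R(xy\inv,x)\ge\lambda_R(y)-o(|y|)$.
\end{enumerate}
\end{proposition}
\begin{proof}
In case (2), fix any regular $b\in A_\ver^+$. Let $u=u_\hor u_\ver\in I^-$ and $p\in I_\hor^+$ be uniform and independent, and set $g:=xuy\inv p$. In this proof, averages refer to this random element. By \eqref{eq:iwahori},
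\[ gP=xuP,\qquad V(g)=V(xy\inv),\qquad V(gy)=V(x). \]
Moreover $g=xy\inv\omega u_\ver$, where $\omega$ is uniform in $\Omega:=yI_\hor^-y\inv I_\hor^+\subseteq I_\hor$. As $|\Omega|\ge e^{-O(|y|)}$, there is a constant $C'$ such that $m:=\lceil C'|y|\rceil$ satisfies
\begin{equation}\label{eq:m}
|\Omega|^{-1/2}e^{-cm|b|}\le e^{-|y|}.
\end{equation}

(1) Let $M$ be as in Proposition~\ref{prop:extremal}. By $P$-invariance, the conditional law of $M$ given a point $g'\in G$ depends only on $g'P$. It is defined on a conull $\Gamma$-invariant subset of $G/P$, and is equivariant there. Let $B_{g'}$ be the mean of $\beta_M$ under this law. Then $B_{g'}$ is additive, and is bounded above by both $d_{N_a(g')}$ and $d_{N_b(g')}$. The law of $gP$ is absolutely continuous, so $B_g$ is almost surely defined. It suffices to show that the average of $B_g(g,gy)$ is at least $\chi_M(y)-o(|y|)$.

Fix $s\in\NN$ and put $g_0:=ga^{-sm}b^m$. Then
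\[ B_g(g,gy)=-B_g(g_0,g)+B_g(g_0,gyb^m)-B_g(gy,gyb^m). \]
We estimate the three terms in turn.

First, $B_g(g_0,g)\le d_{N_b(g)}(g_0,g)$. By Proposition~\ref{prop:upper}, applied for each fixed $\omega$, its average is at most $m\lambda_{N_b}(sa-b)+o(|y|)$.

Secondly, $B_g(g_0,gyb^m)=f(gb^m)$, where $f(g'):=B_{g'}(g'a^{-sm},g'y)$. The function $f$ is right $I_\ver^+$-invariant, and $\|f\|_\infty=O(|y|)$. By Lemma~\ref{lem:mixing} and \eqref{eq:m}, the average of this term is $\chi_M(sma+y)+O(1)$.

Thirdly, $B_g(gy,gyb^m)=\sum_{j=0}^{m-1}f'(xub^j)$, where $f'(g'):=B_{g'}(g',g'b)$ is bounded and right $I^+$-invariant. By Lemma~\ref{lem:mixing} for the set $I_\hor$, the average of this term is $m\chi_M(b)+O(1)$.

Altogether, the average of $B_g(g,gy)$ is at least
\[ \chi_M(y)-m\big(\lambda_{N_b}(sa-b)-\chi_M(sa-b)\big)-o(|y|). \]
The bracket tends to $0$ as $s\to\infty$, and $C'$ does not depend on $s$. This proves (1).

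(2) Proposition~\ref{prop:upper}, with $\hor$ and $\ver$ interchanged, gives
\begin{equation}\label{eq:vertsmall}
d_R(x',x'z)=o(|z|)\qquad\text{uniformly for }x'\in G,\ z\in A_\ver.
\end{equation}
Hence $d_R(g,gy)\ge d_R(gb^m,gb^my)-o(|y|)$. By Lemma~\ref{lem:mixing} and \eqref{eq:m}, the average of $d_R(gb^m,gb^my)$ is at least $\lambda_R(y)-O(1)$.
\end{proof}

\section{Commensurated subgroups}\label{s:comm}

We now take $G_\hor=G_1$ and $G_\ver=G_2\times\dots\times G_r$. Until the end of \S\ref{ss:vanishing}, $\Delta$ is a commensurated subgroup of $\Gamma$ with unbounded projection to $G_1$, and we assume that $\rho(\Delta)$ is relatively compact in $H$.

\subsection{Asymptotic pairs}

Call $(Y,Z)\in\fa_1^+\times\fa_\ver^+$ an \emph{asymptotic pair} if it is the limit of $(\kappa_\hor(\delta_n),\kappa_\ver(\delta_n\inv))/t_n$ for some $\delta_n\in\Delta$ and $t_n\to\infty$. Interchanging $\hor$ and $\ver$ in Section~\ref{s:extremal} defines a linear form $\chi_{b,a}$ on $\fa_\ver$.

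\begin{lemma}\label{lem:compare}
Let $(Y,Z)$ be an asymptotic pair.
\begin{enumerate}
\item For regular $a\in A_1^+$ and $b\in A_\ver^+$, we have $\chi_{a,b}(Y)\le\lambda_{N_a}(Z)$ and $\chi_{b,a}(Z)\le\lambda_{N_b}(Y)$.
\item If $R$ is a closed normal subgroup of $H$ with $\lambda_R=0$ on $\fa_\ver$, then $\lambda_R(Y)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta\in\Delta$, $y=\kappa_\hor(\delta)$ and $z=\kappa_\ver(\delta\inv)$. Then $\delta=kyz\inv k'$ with $k,k'$ in a fixed compact set. Put $x:=ky$. Since $\rho(\Delta)$ is relatively compact, $V(\delta)$ is at bounded distance from $V(1)$. Hence $V(xy\inv)$ is at bounded distance from $V(xz\inv)$, uniformly in $\delta$.

Proposition~\ref{prop:lower}(1), followed by Proposition~\ref{prop:upper} with $\hor$ and $\ver$ interchanged, gives
\begin{align*}
\chi_{a,b}(y)-o(|y|)&\le\int_{I_\hor^-}d_{N_a(xu)}(xy\inv,x)\,du\\
&\le\int_{I_\hor^-}d_{N_a(xu)}(xuz\inv,xu)\,du+O(1)\le\lambda_{N_a}(z)+o(|z|).
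\end{align*}
This proves the first inequality in (1), and the second is symmetric. In the same way, Proposition~\ref{prop:lower}(2) and \eqref{eq:vertsmall} give $\lambda_R(y)\le o(|y|)+o(|z|)$, which proves (2).
\end{proof}

The next lemma uses that $\Delta$ is commensurated. The use of a finite set of test elements follows \cite{AMS95}.

\begin{lemma}\label{lem:pairs}
There are asymptotic pairs $(Y,Z)$ and $(Y',Z)$ with $\omega_\alpha(Y'-Y)>0$ for every simple root $\alpha$ of $G_1$.
\end{lemma}
\begin{proof}
\emph{Step 1: there is a finite set $\Sigma\subseteq\Delta$ such that $\Sigma^k$ has at least $2^k$ distinct images in $G_1/I_1$, for all $k$.}

The projection of $\Delta$ to $G_1$ is infinite, and the identity component of its Zariski closure is normalized by the projection of $\Gamma$. So it is Zariski dense. Suppose that $\Delta$ had an invariant mean on $G_1/I_1$. Averaging the translates of an $I_1$-invariant measure, we would obtain a $\Delta$-invariant probability measure on the projective space of $\sigma_\alpha$. Since $\sigma_\alpha(\Delta)$ is unbounded, Furstenberg's lemma \cite[\S3.2]{Zi84} would give a finite index subgroup of $\Delta$ preserving a proper non-zero subspace. This contradicts Zariski density. By F{\o}lner's criterion, some finite $\Sigma\subseteq\Delta$ therefore satisfies $|\Sigma F|\ge2|F|$ for all finite $F\subseteq G_1/I_1$.

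\smallskip
\emph{Step 2: there are $\gamma_1,\dots,\gamma_l\in\Gamma$, each generating a subgroup bounded in $G_\ver$, a compact set $\Omega\subseteq G_1$ and $\eps>0$ with the following property. For each $g\in G_1\setminus\Omega$ there is $j$ such that}
\begin{equation}\label{eq:expand}
\|\sigma_\alpha(\gamma_j^ng\gamma_j^{-n})\|\ge\eps e^{\eps n}\|\sigma_\alpha(g)\|\qquad\text{for all $\alpha$ and all }n\ge0.
\end{equation}
Here $\Gamma$ acts through its projection to $G_1$.

Let $\gamma\in\Gamma_1$ have infinite order. It acts as a hyperbolic isometry on the building of $G_1$, so it has spectral radius greater than $1$ in every non-trivial algebraic representation of $G_1$. Let $G_1$ act by conjugation on the endomorphisms of the space of $\sigma_\alpha$. Let $\mathcal E_\alpha$ be the sum of the generalized eigenspaces of $\gamma$ for the eigenvalues of modulus at most $1$. Then $G_1$ acts trivially on $\bigcap_{h\in G_1}h\mathcal E_\alpha$. By Schur's lemma this space contains no non-zero singular matrix.

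Let $(X_\alpha)_\alpha$ be a tuple of singular matrices of norm one. The conditions $X_\alpha\notin h\mathcal E_\alpha$ on $h$ are Zariski open and non-empty, so some $h\in\Gamma$ satisfies all of them. Then conjugation by $(h\gamma h\inv)^n$ expands every $X_\alpha$ exponentially, uniformly on a neighbourhood of the tuple. The set of such tuples is compact, so finitely many of these neighbourhoods cover it. As $g\to\infty$, the tuple $(\sigma_\alpha(g))_\alpha$, rescaled to have entries of norm one, approaches this set. This proves Step 2.

\smallskip
\emph{Step 3.} The subgroup $\Delta_n:=\Delta\cap\bigcap_j\gamma_j^{-n}\Delta\gamma_j^n$ has index at most $\prod_j[\Delta:\Delta\cap\gamma_j\inv\Delta\gamma_j]^n$ in $\Delta$. By Step 1, for some $k=O(n)$ there is a left coset of $\Delta_n$ containing $2^n$ elements of $\Sigma^k$ with distinct images in $G_1/I_1$. For large $n$, two of them, $s$ and $s'$, are such that $\delta_n:=s\inv s'\in\Delta_n$ projects outside $\Omega$. Note that $|\kappa(\delta_n)|=O(n)$.

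Choose $j$ as in Step 2, and set $\delta_n':=\gamma_j^n\delta_n\gamma_j^{-n}\in\Delta$. Then $|\kappa(\delta'_n)|=O(n)$, and the inverses of $\delta_n$ and $\delta_n'$ have the same $\kappa_\ver$ up to a bounded error. By \eqref{eq:expand},
\[ \omega_\alpha(\kappa_\hor(\delta_n'))\ge\omega_\alpha(\kappa_\hor(\delta_n))+\eps n-O(1). \]
Divide by $n$ and pass to a convergent subsequence.
\end{proof}

\begin{proposition}\label{prop:unmixed}
\begin{enumerate}
\item There are regular $a\in A_1^+$ and $b\in A_\ver^+$ with $\lambda_{N_b}(a)<c_0|a|$.
\item Let $R$ be a closed normal subgroup of $H$ with $\lambda_R(b)=0$ for some regular $b\in A_\ver^+$. Then $\lambda_R=0$ on $\fa_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Y,Y',Z$ be as in Lemma~\ref{lem:pairs}.

(1) There is $c_1>0$ with $\chi(Y'-Y)\ge c_1\|\chi\|$ for all dominant forms $\chi$ on $\fa_1$. Given $\eps>0$, choose regular $a,b$ such that $Y$ lies within $\eps$ of $\RR_+a$ and $Z$ lies within $\eps$ of $\RR_+b$. The $\Lambda$-Lipschitz functions $\chi_{a,b}$ and $\lambda_{N_b}$ agree on $\RR_+a$. Likewise $\chi_{b,a}$ and $\lambda_{N_a}$ agree on $\RR_+b$. By Lemma~\ref{lem:compare}(1),
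\[ \chi_{a,b}(Y')\le\lambda_{N_a}(Z)\le\chi_{b,a}(Z)+2\Lambda\eps\le\lambda_{N_b}(Y)+2\Lambda\eps\le\chi_{a,b}(Y)+4\Lambda\eps. \]
Since $\chi_{a,b}$ is dominant, $\|\chi_{a,b}\|\le4\Lambda\eps/c_1$. For small $\eps$ we get $\lambda_{N_b}(a)=\chi_{a,b}(a)<c_0|a|$.

(2) The zeros of $\lambda_R$ in $\fa$ form a convex cone which is invariant under the Weyl group. It contains the regular element $b$, hence $\fa_\ver$. By Lemma~\ref{lem:compare}(2) it then contains $Y'\neq0$. As the root system of $G_1$ is irreducible, it contains $\fa_1$.
\end{proof}

\subsection{Vanishing of the horizontal drift}\label{ss:vanishing}

\begin{lemma}\label{lem:centralizer}
Assume that $\Rad(H)=\{1\}$. Let $\theta$ be a $\Gamma_1$-invariant probability measure on $H$, let $\Theta$ be the closed normal subgroup generated by its support, and let $R$ be the centralizer of $\Theta$ in $H$. Then $\lambda_R(a)=\lambda_H(a)$ for all $a\in A_1$.
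\end{lemma}
\begin{proof}
The group $H$ is compactly generated. Let $|\cdot|_H$ be a word length on it. We first arrange that $|\cdot|_H$ is $\theta$-integrable and that the support of $\theta$ topologically generates $\Theta$.

Put $f_k:=\min(|\cdot|_H,k)$, and let $\bar f_k$ be its projection to the $\Gamma_1$-invariant functions in $L^2(\theta)$. Each generator of $\Gamma_1$ changes $f_k$ by an amount bounded independently of $k$. By property (T), $\|f_k-\bar f_k\|_2$ is bounded. By Fatou's lemma, the invariant function $\bar f:=\sup_k\bar f_k$ satisfies $|\cdot|_H-\bar f\in L^2(\theta)$. So the restrictions of $\theta$ to the sets $\{\bar f\le k\}$ are $\Gamma_1$-invariant, have finite first moment, and exhaust $\theta$. Their $\Gamma$-translates have finite $\Gamma_1$-orbits, since $\Gamma_1$ is commensurated. Replace $\theta$ by a sum of the averages over these countably many orbits, with rapidly decreasing positive weights. As $\rho(\Gamma)$ is dense, its support topologically generates $\Theta$.

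Now consider the probability space $\Gamma_1\backslash(G_1\times I_\ver\times H^\NN)$, where $H^\NN$ carries $\theta^\NN$, with the transformation $(g,(v_i))\mapsto(ga,(v_i))$. Note that $\Gamma_1\backslash(G_1\times I_\ver)=\Gamma\backslash G$. Let $V_n:=V(ga^n)$. Let $W_n^k$ be the intersection of the conjugates of $V_n$ by all words of length at most $k$ in $v_1^{\pm1},\dots,v_k^{\pm1}$. For $g$ in a bounded fundamental domain, $\log[V_0:W_0^k]$ is at most a constant times $1+\sum_{i\le k}|v_i|_H$, so it is integrable.

Proposition~\ref{prop:BW}, with $E=H$, gives a locally elliptic subgroup $N$ with $\EE\,\beta_N(V_0,V_n)=n\lambda_H(a)$. Since $v_i^{\pm1}W_n^{k+1}v_i^{\mp1}\subseteq W_n^k$ for $i\le k$, every $v_i$ normalizes $N$. Almost surely the $v_i$ are dense in the support of $\theta$, so $\Theta$ normalizes $N$. Hence
\[ [N,\Theta]\subseteq N\cap\Theta\subseteq\Rad(\Theta)=\{1\}. \]
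Thus $N\le R$, and $n\lambda_H(a)\le\EE\,d_R(V_0,V_n)$ for all $n$. So $\lambda_H(a)\le\lambda_R(a)$, and the reverse inequality is trivial.
\end{proof}

\begin{proposition}\label{prop:bounded}
The group $\rho(\Gamma_1)$ is relatively compact in $H$.
\end{proposition}
\begin{proof}
The preimage in $H$ of a compact subgroup of $H/\Rad(H)$ is locally elliptic, and $\Gamma_1$ is finitely generated. So we may assume that $\Rad(H)=\{1\}$.

\smallskip
\emph{Step 1: $\lambda_H=0$ on $\fa_1$.} Take $a,b$ as in Proposition~\ref{prop:unmixed}(1). Let $\theta$ be the measure given by Lemma~\ref{lem:gap} for the field $N_b$, and define $\Theta$ and $R$ as in Lemma~\ref{lem:centralizer}. The group $R\cap\Theta$ is the centre of $\Theta$. It has no non-trivial compact subgroup, because $\Rad(\Theta)=\{1\}$, so it is discrete. Since $\Theta\cap N_b(g)$ is open in $N_b(g)$, the group $R\cap N_b(g)$ is discrete for almost every $g$.

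Consequently $\beta_{R\cap N_b(g)}(g,gb)=\phi(gb)-\phi(g)$, where $\phi(g):=\log|R\cap N_b(g)\cap V(g)|$. A bounded coboundary of a measurable function has mean zero. By Corollary~\ref{cor:Na}, $\lambda_R(b)=\chi_{R\cap N_b}(b)=0$. Proposition~\ref{prop:unmixed}(2) and Lemma~\ref{lem:centralizer} now give $\lambda_H=\lambda_R=0$ on $\fa_1$.

\smallskip
\emph{Step 2: $\rho(\Gamma_1)$ normalizes a compact open subgroup $U$.} The group $H$ is unimodular, as $\Gamma$ has finite abelianization. By Step 1 and Lemma~\ref{lem:gap}(2), $\Gamma_1$ fixes a unit vector $f\ge0$ in $L^2(H)$. The function $h\mapsto\int_Hf(hv)f(v)\,dv$ is continuous, vanishes at infinity and is $\Gamma_1$-invariant. The set where it exceeds $1/2$ is thus a relatively compact $\Gamma_1$-invariant identity neighbourhood. A compact open subgroup contained in it is moved by a bounded amount under $\Gamma_1$. We conclude by the theorem recalled at the end of \S\ref{ss:tdlc}.

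\smallskip
\emph{Step 3: $O:=\rho(\Gamma_1)U$ is compact.} We use the normal subgroup theorem, in the spirit of \cite{FMvL}. The open subgroup $O$ is commensurated by $\rho(\Gamma)U=H$. Let $H^*$ be the subgroup of elements of $H$ whose $O$-conjugacy class is relatively compact. It depends only on the commensurability class of $O$, so it is normal in $H$. It also contains $U$. Hence $\rho\inv(H^*)$ is a normal subgroup of $\Gamma$ containing a finite index subgroup of $\Delta$. It is therefore infinite, and so has finite index.

It follows that a finite index subgroup of the finitely generated group $O/U$ has finite conjugacy classes. Thus $O/U$ is virtually abelian. As a quotient of $\Gamma_1$ it has property (T), so it is finite.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{ss:proofA}

Let $\Delta\le\Gamma$ be commensurated, and let $J$ be the set of indices $i$ such that $\Delta$ has unbounded projection to $G_i$. This is the only possible choice of $J$, because $\Gamma_{J'}$ projects to a cocompact lattice of $G_{J'}$ for every $J'$. Passing to a finite index subgroup of $\Delta$, we may assume that $\Delta\le\Gamma_J$. If $J=\varnothing$, both groups are finite. Otherwise we may assume that $1\in J$.

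Let $H$ be the closure of the image of $\Gamma$ in the symmetric group of $\Gamma/\Delta$. It is a second countable tdlc group, and $\Delta$ is the preimage of a compact open subgroup \cite[\S3]{SW13}. By Proposition~\ref{prop:bounded}, $\Delta\cap\Gamma_1$ has finite index in $\Gamma_1$.

We finish with a standard argument, which goes back to Venkataramana. Since $\Gamma_1$ projects densely to $I_\ver$, the closure $L$ of the projection of $\Delta$ to $G_\ver$ is open. Let $j\in J\setminus\{1\}$. The projection of $L$ to $G_j$ is open and unbounded, so it equals $G_j$. Then $L\cap G_j$ is an open normal subgroup of $G_j$, and $L\supseteq G_j$. Hence the projection of $\Gamma_J$ to $G_\ver$ lies in $LI_\ver$, which means that $\Gamma_J=\Delta\Gamma_1$. Therefore $[\Gamma_J:\Delta]=[\Gamma_1:\Delta\cap\Gamma_1]<\infty$. \qed

\subsection{Proof of Corollary~\ref{cor:B}}

Let $G$ be the product of the groups $\mathbf G(K_v)$ over the isotropic places $v\in S$. The other factors are compact and $\mathbf G$ is $K$-anisotropic. So an $S$-arithmetic subgroup $\Gamma$ embeds as a cocompact lattice in $G$, which is irreducible by strong approximation (see \cite[\S I.3.2 and \S II.6]{Ma91}). The group $\Gamma_\varnothing$ is finite. For $J\ne\varnothing$, the group $\Gamma_J$ is $S'$-arithmetic, where $S'$ consists of $J$ and the archimedean places. Now apply Theorem~\ref{thm:A}. \qed

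\subsection{Proof of Corollary~\ref{cor:C}}

Let $U\le H$ be compact open. As $H$ is non-discrete, $\rho\inv(U)$ is infinite. By Theorem~\ref{thm:A} it is commensurable with $\Gamma_{J'}$ for some non-empty $J'$. Let $J$ be the complement of $J'$, and let $L$ be the closure of the image of $\Gamma$ in $H\times G_J$.

The open subgroups $L\cap(U\times G_J)$ and $L\cap(H\times\prod_{i\in J}I_i)$ of $L$ are the closures of the images of $\rho\inv(U)$ and $\Gamma_{J'}$. Both are therefore compact. So the projections from $L$ to $H$ and to $G_J$ are proper with dense image, hence are quotient maps with compact kernel. Every compact normal subgroup of $G_J$ is central. Thus the preimage $\widetilde C$ of $Z(G_J)$ in $L$ is compact and contains the kernel of $L\to H$. Its image $C$ in $H$ satisfies $H/C\cong L/\widetilde C\cong G_J/Z(G_J)$, compatibly with the maps from $\Gamma$. \qed

\end{document}
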